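\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[paper=a4paper,text={145mm,215mm},centering]{geometry}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\ol}{\overline}
\newcommand{\hot}{\mathbin{\widehat{\otimes}}}
\newcommand{\fa}{\mathfrak{a}}
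\newcommand{\fb}{\mathfrak{b}}
\DeclareMathOperator{\lt}{lt}

\begin{document}

\title{Leading terms, free pro-$p$ products, and knot concordance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a loop theorem for knot concordance. If a curve in a knot exterior is null-homotopic in the exterior of a topological concordance, then its leading term in the lower central series of the commutator subgroup lies in the ideal generated by an isotropic submodule of the $p$-adic Alexander module. This holds for every knot and at every depth. It follows that for many knots, such as the two-bridge knots whose Alexander polynomial is irreducible modulo some prime, the whole knot group injects into the group of every concordance. We deduce that a Cheeger-Gromov invariant of a universal cover extends from these knots to a concordance homomorphism, and that infection along any essential curve in their exteriors is an operator of infinite rank.
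\end{abstract}

\maketitle

\section{Introduction}

This article proves one theorem and derives two applications from it. The theorem restricts the \emph{curves that can become null-homotopic} in the exterior of a concordance or of a slice disc. The first application is a real-valued \emph{concordance homomorphism}. The second is a criterion for \emph{satellite knots} to be non-slice, valid at every depth of the derived series.

\subsection{Curves in concordance exteriors}

Let $K\subset S^3$ be an oriented knot, with exterior $X_K$, group $\pi_K$ and commutator subgroup $\pi_K'$. A \emph{filling} of $K$ is a compact topological $4$-manifold $W$ with the integral homology of a circle, such that $X_K\subset\partial W$ and a meridian of $K$ generates $H_1(W;\Z)$. The exterior of a concordance from $K$ to any knot is a filling. So is the exterior of a slice disc for any knot that has $K$ as a connected summand.

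Many higher order slice obstructions begin by showing that a chosen curve survives in every filling. Classically, the elements of the rational Alexander module that die in a filling form an isotropic submodule. Miller and Powell~\cite{MP} deal with curves in the second derived subgroup by computing twisted Blanchfield pairings, one example at a time. We will show that a form of the classical restriction holds at all depths.

For a group $G$, let $I\subset\Q[G]$ be the augmentation ideal and put
\[\gamma_dG:=\{g\in G\mid g-1\in I^d\},\qquad \gamma_\infty G:=\textstyle\bigcap_d\gamma_dG.\]
This is the rational lower central series. The group $G$ is residually torsion-free nilpotent if and only if $\gamma_\infty G=1$. Let $H:=H_1(\pi'_K;\Q)$ be the rational Alexander module. Since $H_2(\pi_K';\Q)=0$, for $G=\pi_K'$ we have $I^d/I^{d+1}=H^{\otimes d}$ by~\cite{Stallings}. The \emph{leading term} of $\eta\in\gamma_d\pi_K'\smallsetminus\gamma_{d+1}\pi_K'$ is the nonzero class $\lt(\eta)\in H^{\otimes d}$ of $\eta-1$. For $\eta\in\gamma_\infty\pi_K'$ we set $\lt(\eta):=0$.

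The space $H$ carries Milnor's nonsingular skew-symmetric pairing $\omega$, and the deck transformation $t$ is an isometry. Call a prime $p$ \emph{good} if it does not divide the leading coefficient of the Alexander polynomial $\Delta_K$. A subspace $U\subset H\otimes\Q_p$ is an \emph{isotropic submodule} if $tU=U$ and $\omega(U,U)=0$. We write $(U)$ for the two-sided ideal that $U$ generates in the tensor algebra of $H\otimes\Q_p$.

\begin{theorem}\label{thm:main}
Let $W$ be a filling of a knot $K$, let $G:=\pi_1(W)$, and let $p$ be a good prime. There is an isotropic submodule $U\subset H\otimes\Q_p$ such that
\[\lt(\eta)\in(U)\]
for every $\eta\in\pi_K'$ whose image lies in $\gamma_\infty G'$. In particular this holds for every $\eta$ that is null-homotopic in $W$.
\end{theorem}

The conclusion is strongest when $U$ is forced to be zero.

\begin{definition}
A knot $K$ is \emph{locally anisotropic} if $H\ne0$ and, for some good prime $p$, the only isotropic submodule of $H\otimes\Q_p$ is zero.
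\end{definition}

This holds whenever $\Delta_K\neq1$ is a product of distinct symmetric irreducible polynomials over $\Q_p$. For example, it holds if $\Delta_K$ is irreducible modulo a good prime, and so for every irreducible quadratic $\Delta_K$. It also holds if the roots of $\Delta_K\ne1$ are simple and lie on the unit circle: use Chebotarev's theorem to choose $p$ whose Frobenius element is complex conjugation.

\begin{corollary}\label{cor:injective}
Let $K$ be locally anisotropic, and let $W$ be a filling with group $G$. Then $\pi_K/\gamma_\infty\pi_K'\to G/\gamma_\infty G'$ is injective. If moreover $\pi_K'$ is residually torsion-free nilpotent, then $\pi_K$ injects into the fundamental group of the exterior of every topological concordance from $K$ to any knot.
\end{corollary}

This is immediate from Theorem~\ref{thm:main}, with $U=0$. The group $\pi_K'$ is residually torsion-free nilpotent for fibred knots, for all two-bridge knots~\cite[Corollary~1.3]{Johnson}, and for pseudo-alternating knots whose Alexander polynomial has prime power leading coefficient~\cite{MM}.

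Here is the idea of the proof. The curves that die pair trivially with one another. Their Poincar\'e duals are therefore cocycles on the image of $\pi_K'$, with values in the group ring of that image. Such cocycles force a group to split as a free product, and the splitting can be read off on leading terms. The model is Maskit's theorem on planar covering surfaces~\cite{Maskit}. As $\pi_K'$ is usually infinitely generated, we carry out the argument in its pro-$p$ completion.

\subsection{A concordance homomorphism}

Since we now know the kernel exactly, we can use the Cheeger-Gromov invariant $\rho^{(2)}$ of the entire quotient $\Gamma_K:=\pi_K/\gamma_\infty\pi_K'$. If $\Delta_K\neq1$, the peripheral subgroup $\Z^2$ injects into $\Gamma_K$. Let $Y$ be the exterior of the figure eight knot, which will serve as a symmetric cap. Glue $-Y$ to $X_K$, matching meridians and longitudes, and define
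\[\rho_\infty(K):=\rho^{(2)}\big(X_K\cup-Y,\ \pi_1(X_K\cup-Y)\to\Gamma_K*_{\Z^2}\pi_1(Y)\big)\in\R.\]
When $\pi_K'$ is residually torsion-free nilpotent, this is the invariant of the \emph{universal} cover of $X_K\cup-Y$. Let $\CC$ denote the topological knot concordance group.

\begin{theorem}\label{thm:hom}
There is a homomorphism $\CC\to\R$ whose value on every locally anisotropic knot $K$ is $\rho_\infty(K)$.
\end{theorem}

\subsection{Satellite knots}

An \emph{infection curve} for a knot $R$ is a curve $\eta\subset X_R$ that is unknotted in $S^3$ and has linking number zero with $R$. Replacing a neighbourhood of $\eta$ by the exterior of a knot $J$, with the meridian of $J$ glued to the longitude of $\eta$ and vice versa, produces the satellite knot $R_\eta(J)$. Let $\rho_0(J)$ be the average over the circle of the Tristram-Levine signature function of $J$, and let $c(R)$ be the crossing number of $R$.

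\begin{theorem}\label{thm:satellite}
Let $\eta$ be an infection curve for a knot $R$. Suppose that for some good prime $p$ we have $\lt(\eta)\notin(U)$ for every isotropic submodule $U\subset H\otimes\Q_p$. Then $R_\eta(J)$ has infinite order in $\CC$ whenever $|\rho_0(J)|>10^8c(R)$.
\end{theorem}

For locally anisotropic knots no large constant is needed, and we obtain a complete answer.

\begin{theorem}\label{thm:rank}
Let $\eta$ be an infection curve for a locally anisotropic knot $R$.
\begin{enumerate}
\item[(i)] If $\eta\notin\gamma_\infty\pi_R'$, then $\rho_\infty(R_\eta(J))=\rho_\infty(R)+\rho_0(J)$ for every $J$. Consequently $\rho_0(J)$ is determined by the concordance class of $R_\eta(J)$, and the knots $R_\eta(J)$ generate a subgroup of $\CC$ of infinite rank.
\item[(ii)] Suppose that $\pi_R'$ is residually torsion-free nilpotent. Then $J\mapsto R_\eta(J)$ is constant on $\CC$ if $\eta$ is null-homotopic in $X_R$, and has infinite rank otherwise.
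\end{enumerate}
\end{theorem}

We compare these results with earlier work.

\begin{enumerate}
\item Gordon~\cite{Gordon} proved that the group of the smaller end of a \emph{ribbon} concordance injects. Casson and Gordon~\cite{CG} proved a loop theorem for homotopy ribbon discs of fibred knots. Theorem~\ref{thm:main} makes no ribbon or fibredness assumption.
\item Cochran and Teichner~\cite{CT} and Cochran and T.~Kim~\cite{CK} showed, for suitable knots, that \emph{some} curve of each depth survives. Cochran, Harvey and Leidy~\cite{CHL} treated curves arising from iterated satellites. The method of~\cite{MP} tests a \emph{given} curve in the second derived subgroup. Theorem~\ref{thm:satellite} tests a given curve of any depth by linear algebra, and in Theorem~\ref{thm:rank}(ii) \emph{every} essential curve works. The passage from a surviving curve to a non-slice knot follows the strategy of these papers and of~\cite{COT1,COT2}.
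\item C.~Davis~\cite{Davis} used metabelian $\rho$-invariants to define homomorphisms on subgroups of $\CC$ generated by anisotropic knots. Theorem~\ref{thm:hom} is of the same kind, with the metabelian quotient replaced by $\Gamma_K$.
\item Hedden and Pinz\'on-Caicedo~\cite{HP} conjectured that every non-constant satellite operator has infinite rank. They proved this for nonzero winding number using signatures, and gave a gauge theoretic criterion in the smooth category for winding number zero. With Theorem~\ref{thm:rank}(ii), the topological form of the conjecture holds for every pattern whose underlying knot is as in that theorem.
\end{enumerate}

Our results have two limitations. They say nothing about curves in $\gamma_\infty\pi_K'$, and indeed such curves can die, as they do for Freedman's slice discs of knots with $\Delta_K=1$. Also, we do not know whether $\Q_p$ can be replaced by $\Q$ in Theorem~\ref{thm:main}.

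\subsection*{Conventions.}
Manifolds are compact, connected and oriented, apart from their covers. Concordances and slice discs are locally flat, so our obstructions also apply in the smooth category. We write $M_K$ for the zero-framed surgery on $K$, and $-K$ for the concordance inverse. Subgroups of pro-$p$ groups are closed, their homomorphisms and cocycles are continuous, and $\amalg$ is the free pro-$p$ product. A cocycle satisfies $\delta(gh)=\delta(g)+g\delta(h)$, and a coboundary has the form $g\mapsto(g-1)u$.

\section{Duality with unipotent coefficients}\label{sec:duality}

In this section we turn elements that die in a filling into cocycles. Until the end of Section~\ref{sec:proof}, fix $K$, $W$, $G$ and $p$ as in Theorem~\ref{thm:main}. Write $X:=X_K$, $\pi:=\pi_K$ and $M:=\partial W$, and use a tilde for infinite cyclic covers. In these sections $H$ denotes $H_1(\wt X;\Q_p)$, and $B:=H_1(\wt W;\Q_p)$.

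\subsection{The pro-$p$ completion of the commutator subgroup}

The Alexander module is $\Z$-torsion-free and is annihilated by $\Delta_K$, whose extreme coefficients are prime to $p$. So $H_1(\wt X;\Z_{(p)})$ is free of finite rank. The higher homology of $\wt X$ vanishes. Choose $e_1,\dots,e_n\in\pi'$ representing a basis. The corresponding map from a wedge of circles to $\wt X$ is an isomorphism on $\Z_{(p)}$-homology. By Stallings' theorem~\cite{Stallings}, the pro-$p$ completion $F$ of $\pi'$ is the free pro-$p$ group on the $e_i$. Let $I_F$ be the augmentation ideal of $\Z_p[[F]]$. For any basis $\{x_i\}$ of $F$, it is a free right module on the elements $x_i-1$.

A \emph{unipotent module} for a group is a finitely generated $\Z_p$-module or a finite dimensional $\Q_p$-vector space, with a linear action for which some power of the augmentation ideal acts as zero. Let $V$ be a unipotent $\pi'$-module. The action extends continuously to $F$. Since $V$ has a finite filtration with trivial quotients, the five lemma shows that the wedge of circles computes the homology and cohomology of $\wt X$ with coefficients in $V$. Thus
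\[H_1(\wt X;V)=\ker\big(I_F\otimes_{\Z_p[[F]]}V\to V\big),\qquad H^1(\wt X;V)=H^1(F;V).\]
In particular, if $r\in F$ acts trivially on $V$ and $v\in V$, then $(r-1)\otimes v\in H_1(\wt X;V)$.

\subsection{Milnor duality}

\begin{lemma}\label{lem:finite}
For $i>0$, the space $H_i(\wt W;\Q)$ is finite dimensional, and $t^q-1$ acts invertibly on it when $q$ is $1$ or a prime power.
\end{lemma}

\begin{proof}
By the Wang sequence, $t-1$ is surjective on the finitely generated $\Z[t^{\pm1}]$-module $H_i(\wt W;\Z)$. So this module is annihilated by some $f\in\Z[t^{\pm1}]$ with $f(1)=1$. Such an $f$ is coprime to $t^q-1$ over $\Q$.
\end{proof}

Poincar\'e duality shows that $M$ is connected and that $H_1(M;\Z)\cong H_1(W;\Z)$. It follows that $H_*(\wt M;\Q)$ is finite dimensional too.

We recall Milnor's theorem~\cite{Milnor}. Let $\wt Z$ be a connected infinite cyclic cover of a $d$-manifold $Z$. Let $[\wt Z]\in H_{d-1}(\wt Z,\partial\wt Z;\Z)$ be the image of the fundamental class under the connecting map of the Wang sequence. If $k$ is a field and $H_*(\wt Z;k)$ is finite dimensional, then cap product with $[\wt Z]$ gives isomorphisms
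\[H^i(\wt Z,\partial\wt Z;k)\cong H_{d-1-i}(\wt Z;k),\qquad H^i(\wt Z;k)\cong H_{d-1-i}(\wt Z,\partial\wt Z;k).\]
The proof uses only Poincar\'e duality and finite homotopy type, so it applies to topological manifolds.

By the five lemma, the same isomorphisms hold for $\wt X$, $\wt M$ and $\wt W$ with coefficients in any unipotent $\Q_p$-vector space. For $\wt X$ they also hold over $\F_p$, hence over $\Z_p$ by Nakayama's lemma, and hence for every unipotent module. We obtain a homomorphism
\[D\colon H_1(\wt X;V)\cong H^1(\wt X,\partial\wt X;V)\to H^1(F;V),\]
natural in $V$. For a trivial module $V$ it is given by the Milnor pairing:
\begin{equation}\label{eq:trivial}
D(x\otimes v)(y)=\omega(y,x)\,v.
\end{equation}

\begin{lemma}\label{lem:extend}
Let $V$ be a unipotent $G'$-module over $\Q_p$. If $\sigma\in H_1(\wt X;V)$ maps to zero in $H_1(\wt W;V)$, then $D(\sigma)$ is the restriction of a class in $H^1(G';V)$.
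\end{lemma}

\begin{proof}
Write $\sigma=\alpha\cap[\wt X]$ with $\alpha\in H^1(\wt X,\partial\wt X;V)$, and let $\alpha'\in H^1(\wt M;V)$ be the extension of $\alpha$ by zero. Up to sign, $\alpha'\cap[\wt M]$ is the image of $\sigma$ in $H_1(\wt M;V)$. By hypothesis this image comes from $H_2(\wt W,\wt M;V)$. Duality for $\wt W$ shows that it equals $\partial(\xi\cap[\wt W])=\pm\,\xi|_{\wt M}\cap[\wt M]$ for some $\xi\in H^1(\wt W;V)$. Duality for $\wt M$ now gives $\alpha'=\pm\xi|_{\wt M}$. Restrict to $\wt X$.
\end{proof}

Taking $V=\Q_p$ recovers the classical fact that
\[P:=\ker(H\to B)\]
is an isotropic submodule.

\subsection{The cocycles dual to the kernel}

Let $I$ be the augmentation ideal of $\Q_p[G']$, and put $\EE_m:=\Q_p[G']/I^m$. Since $B$ is finite dimensional, so is $\EE_m$. The map from $\pi'$ to the units of $\EE_m$ extends continuously to $F$. Define
\[N:=\bigcap_m\ker(F\to\EE_m^\times),\qquad Q:=F/N,\qquad\Lambda:=\Z_p[[Q]].\]
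The group $Q$ is finitely generated and residually torsion-free nilpotent, so it is torsion-free. Conjugation by a meridian induces an automorphism $t$ of $F$ that preserves $N$. Every element of $\pi'$ that maps into $\gamma_\infty G'$ has image in $N$.

\begin{lemma}\label{lem:embed}
The map $\Lambda\to\varprojlim\EE_m$ is injective.
\end{lemma}

\begin{proof}
Regard $\mu\in\Lambda$ as a measure on $Q$, and suppose that it maps to zero. Let $Q^{(m)}\subset\EE_m$ be the image of $Q$, so that $Q=\varprojlim Q^{(m)}$. A monomial function on the vector space $\EE_m$, restricted to $Q^{(m)}$, is a matrix coefficient of a tensor power of the $G'$-module $\EE_m$. That tensor power is unipotent, so it is a module over some $\EE_{m'}$. Hence the image of $\mu$ on $Q^{(m)}$ integrates every polynomial to zero. Polynomials are dense in the continuous $\Q_p$-valued functions on the compact set $Q^{(m)}$, by the $p$-adic Weierstrass theorem~\cite{Kaplansky}. So this image is zero for all $m$, and $\mu=0$.
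\end{proof}

The ring $\Lambda$ is the inverse limit of its quotients by powers of the augmentation ideal. These quotients are compact unipotent modules, and $H^1(F;-)$ commutes with the limit. Therefore for each $r\in N$ we obtain a class
\[\delta_r:=D\big((r-1)\otimes1\big)\in H^1(F;\Lambda).\]

\begin{proposition}\label{prop:descend}
For $r\in N$, the cocycles representing $\delta_r$ vanish on $N$. Thus they are cocycles on $Q$ with values in $\Lambda$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:embed} it suffices to check this after mapping $\Lambda$ to each $\EE_m$. We have
\[H_1(\wt W;\EE_m)=H_1(G';\EE_m)\subset I\otimes_{\Q_p[G']}\EE_m=I/I^{m+1}.\]
The class $(r-1)\otimes1$ maps to $r-1\in I/I^{m+1}$, which is zero because $r\in N$. By Lemma~\ref{lem:extend}, the image of $\delta_r$ is the restriction of a cocycle $G'\to\EE_m$. Such a cocycle has the form $g\mapsto\xi(g-1)$ for a module homomorphism $\xi\colon I\to\EE_m$, and $\xi$ kills $I^{m+1}$. So its restriction to $F$ vanishes on $N$. Coboundaries also vanish on $N$, since $N$ acts trivially.
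\end{proof}

\section{Cocycles and free pro-$p$ products}\label{sec:ends}

This section is purely algebraic. Call a nontrivial pro-$p$ group \emph{rigid} if it is finitely generated, is not procyclic, and is not a nontrivial free pro-$p$ product. We use the following consequence of the pro-$p$ Kurosh theorem of Herfort and Ribes~\cite[Theorem~4.4]{HR}.

\begin{theorem}\label{thm:kurosh}
A rigid subgroup of a free pro-$p$ product of finitely many groups is conjugate into one of the factors.
\end{theorem}

The next proposition is a form of Stallings' theorem on ends. A pro-$p$ version of that theorem is the subject of Wingberg's preprint~\cite{Wingberg}, and we do not claim the statement as new. We do not rely on that preprint, but give a proof of what we need. Step~1 uses the idea, familiar in noncommutative geometry, of integrating a double derivation to a homomorphism into a free product; compare~\cite{GS}.

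\begin{proposition}\label{prop:ends}
Let $Q$ be a finitely generated torsion-free pro-$p$ group, and let $\Lambda=\Z_p[[Q]]$. Every cocycle $\delta\colon Q\to\Lambda$ restricts to a coboundary on every rigid subgroup of $Q$.
\end{proposition}

\begin{proof}
We will integrate $\delta$ to a homomorphism $Q\to Q\amalg\Z_p$. Let $\BB_m:=\Lambda^{\hot(m+1)}$, with elementary tensors written as words $a_0\zeta a_1\cdots\zeta a_m$. Concatenation makes $\BB:=\prod_{m\ge0}\BB_m$ an algebra. Let $\TT_m\subset\BB_m$ be the closed span of the products of $m$ elements of the form $g\zeta g^{-1}$ with $g\in Q$, and put $\TT:=\prod_m\TT_m$. With the conjugation action of $Q$, we have $\TT_m=\Z_p[[Q^m]]$, where $Q$ acts diagonally on $Q^m$. In particular $\TT_1=\Lambda$.

Write $z$ for a generator of $\Z_p$. Then $Q\amalg\Z_p=\KK\rtimes Q$, where $\KK$ is the free pro-$p$ group on the profinite set $\{gzg^{-1}\mid g\in Q\}$. Sending $z$ to $1+\zeta$ gives the Magnus embedding $\KK\subset1+\TT_{\ge1}$. The degree $m$ terms of the elements of $\KK\cap(1+\TT_{\ge m})$ form the closed span $\LL_m\subset\TT_m$ of the $m$-fold Lie brackets, and $\TT_m/\LL_m$ is $\Z_p$-torsion-free. These facts are the Magnus-Witt theorem for free groups of finite rank, and follow in our case by taking the inverse limit over the finite quotients of $Q$.

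Call a continuous algebra homomorphism $\phi\colon\Lambda\to\BB$ a \emph{lift} if
\[c_\phi(g):=\phi(g)g^{-1}\in1+\TT_{\ge1}\quad\text{for all }g\in Q.\]
In this case $c_\phi(gh)=c_\phi(g)\cdot g\,c_\phi(h)g^{-1}$.

\smallskip
\noindent\emph{Step 1. Given a lift $\phi$ and a cocycle $\beta\colon Q\to\TT_m$ with $m\ge1$, there is a lift $\psi$ with $c_\psi\equiv c_\phi+\beta$ modulo $\TT_{>m}$.}

The formula $b(g):=\beta(g)g$ extends to a continuous derivation $b\colon\Lambda\to\BB_m$. Let $d\colon\BB\to\BB$ apply $b$ to the first letter of a word:
\[d(a_0\zeta a_1\cdots\zeta a_k):=b(a_0)\zeta a_1\cdots\zeta a_k.\]
For $a\in\Lambda$, $w\in\BB_{\ge1}$ and $w'\in\BB$, we have
\[d(aw')=d(a)w'+a\,d(w'),\qquad d(ww')=d(w)w'.\]
By induction, $d^k(aa')=\sum_{i=0}^kd^i(a)\,d^{k-i}(a')$ for $a,a'\in\Lambda$. Hence $e:=\sum_{k\ge0}d^k$ restricts to an algebra homomorphism $\Lambda\to\BB$, and $e(a)\equiv a+b(a)$ modulo $\BB_{>m}$.

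Extend $\phi$ to the algebra endomorphism $\Phi$ of $\BB$ that fixes $\zeta$. It changes a homogeneous element only by terms of higher degree. So $\psi:=\Phi\circ e$ is congruent to $\phi+b$ modulo $\BB_{>m}$. Both $d$ and $\Phi$ preserve each set $\TT g$, so $\psi$ is a lift.

\smallskip
\noindent\emph{Step 2. The surjection $\TT_m\to\TT_m/\LL_m$ of $Q$-modules splits.}

Since $Q$ is torsion-free, it acts freely on the profinite space $Q^m/S_m$. A free action of a profinite group on a profinite space admits a continuous section~\cite[Lemma~5.6.5]{RZ}. Thus there is a closed $S_m$-invariant set $\Omega\subset Q^m$ such that $Q\times\Omega\to Q^m$ is a homeomorphism. This gives $\TT_m=\Lambda\hot\Z_p[[\Omega]]$ as a module over $Q\times S_m$.

The submodule $\LL_m$ is the image of the operator $\theta\in\Z[S_m]$ that forms left-normed brackets. Hence $\TT_m/\LL_m=\Lambda\hot C$, where $C$ is the cokernel of $\theta$ on $\Z_p[[\Omega]]$. The compact $\Z_p$-module $C$ is a summand of $\TT_m/\LL_m$, so it is torsion-free and therefore projective. So $\TT_m/\LL_m$ is a projective compact $\Lambda$-module.

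\smallskip
\noindent\emph{Step 3. There is a lift $\phi$ such that $c_\phi$ takes values in $\KK$ and $c_\phi\equiv1+\delta$ modulo $\TT_{\ge2}$.}

Step~1, applied to the inclusion $\Lambda\subset\BB$ and to $\delta$, gives a lift with the required linear term. Its values $c_\phi(g)$ lie in $1+\TT_{\ge1}=\KK(1+\TT_{\ge2})$. Suppose inductively that they lie in $\KK(1+\TT_{\ge m})$, with $m\ge2$. Taking the degree $m$ part of $w$ in $k(1+w)$ defines an equivariant homomorphism
\[\KK(1+\TT_{\ge m})\to\TT_m/\LL_m\]
with kernel $\KK(1+\TT_{>m})$. Its composition with $c_\phi$ is a cocycle. By Step~2 this cocycle lifts to a cocycle $-\beta\colon Q\to\TT_m$. Step~1 now changes $\phi$, only in degrees at least $m$, so that $c_\phi$ takes values in $\KK(1+\TT_{>m})$. These lifts converge, and the limit takes values in the closed subgroup $\KK$.

\smallskip
\noindent\emph{Step 4.} The map $g\mapsto c_\phi(g)g$ is a homomorphism $Q\to Q\amalg\Z_p$ that splits the projection to $Q$. Let $Q_1\subset Q$ be rigid. By Theorem~\ref{thm:kurosh}, the image of $Q_1$ lies in $kQk^{-1}$ for some $k\in\KK$. Projecting to $Q$ shows that $c_\phi(g)g=kgk^{-1}$ for $g\in Q_1$. If $k\equiv1+k_1$ modulo $\TT_{\ge2}$, the degree one part of this equation reads $\delta(g)=(1-g)k_1$.
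\end{proof}

\section{Leading terms of the kernel}\label{sec:proof}

We return to the notation of Section~\ref{sec:duality}, and prove Theorem~\ref{thm:main}.

\subsection{An adapted basis}

The minimal number of generators is additive under $\amalg$. So we can write
\[Q=Q_0\amalg Q_1\amalg\dots\amalg Q_s,\]
with $Q_0$ free and $Q_1,\dots,Q_s$ rigid. Lift minimal generating sets of the factors to $F$, and complete them to a basis of $F$ using elements of $N$. This gives
\[F=F_-\amalg F_0\amalg\dots\amalg F_s,\qquad H=L_-\oplus L_0\oplus\dots\oplus L_s,\]
where $F_-\subset N$, the map $F_0\to Q_0$ is an isomorphism, and $F_j\to Q_j$ is onto, with kernel $N_j$, say. The subgroup $N$ is normally generated by $F_-$ and the $N_j$. Put
\[L_+:=L_-\oplus L_1\oplus\dots\oplus L_s,\]
and let $\ol L_j:=Q_j^{\mathrm{ab}}\otimes\Q_p$. We write $y\mapsto\ol y$ for the surjection $L_j\to\ol L_j$, and $L_j^0$ for its kernel. For $j\ge1$ we have $\ol L_j\ne0$, since $Q_j$ has a nontrivial torsion-free nilpotent quotient.

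Let $\wh T$ be the algebra of noncommutative power series over $\Q_p$ in the elements $x-1$, for $x$ in our basis. Its associated graded algebra is the tensor algebra $T(H)$. Let $\fa\subset\wh T$ be the closed ideal generated by $\{r-1\mid r\in N\}$, and let $\fb\subset T(H)$ be the ideal spanned by the lowest degree terms of elements of $\fa$. Define $\fa_j\subset\wh T_j$ and $\fb_j\subset T(L_j)$ in the same way from $N_j\subset F_j$. Put
\[\wh A_j:=\wh T_j/\fa_j,\qquad A_j:=T(L_j)/\fb_j.\]
Then $A_j$ is the associated graded algebra of $\wh A_j$, and its degree one part is $\ol L_j$. The diagonal of $Q_j$ makes $A_j$ a Hopf algebra generated by primitive elements. So it is an enveloping algebra, as in~\cite{Quillen}, and in particular it is a domain.

The algebra $\wh T/\fa$ is the completed free product of the $\wh A_j$. Choose homogeneous bases for the positive degree parts of the $A_j$, and lift them to the $\wh A_j$. The alternating words in these lifts form a topological basis of the completed free product, and its filtration is by total degree. Hence its associated graded algebra is the free product of the $A_j$. In other words,
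\begin{equation}\label{eq:generators}
\fb\text{ is generated by }L_-\text{ and }\fb_1,\dots,\fb_s.
\end{equation}

\subsection{Contracting relations}

Fix $j\ge1$. A \emph{relation of degree $m$} is an element $\sigma=\sum_ix_i\otimes a_i\in L_j\otimes A_j$, with each $a_i$ of degree $m$, such that $\sum_i\ol x_ia_i=0$ in $A_j$. For $y\in H$, its \emph{contraction} with $y$ is
\[\iota_y\sigma:=\textstyle\sum_i\omega(y,x_i)a_i\in A_j.\]

\begin{lemma}\label{lem:contract}
The subspace $L_-$ is orthogonal to $L_+$. Moreover, every relation $\sigma\in L_j\otimes A_j$ has the following properties.
\begin{enumerate}
\item[(a)] $\iota_y\sigma=0$ if $y\in L_-$, or if $y\in L_k$ with $k\ge1$ and $k\neq j$.
\item[(b)] There is a homogeneous $u\in A_j$ such that $\iota_y\sigma=\ol y\,u$ for all $y\in L_j$. If $\sigma$ has degree zero, then $u=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Propositions~\ref{prop:descend} and~\ref{prop:ends}, for $r\in N$ the class $\delta_r$ restricts to zero on $F_-$ and on each $F_k$ with $k\ge1$. Let $V$ be a unipotent $Q$-module and let $v\in V$. By naturality for the map $\Lambda\to V$ with $1\mapsto v$, the class $D((r-1)\otimes v)$ restricts to zero on the same subgroups. Taking $V=\Q_p$ and $r\in F_-$, the first assertion follows from~\eqref{eq:trivial}.

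Now let $\sigma$ have degree $m$, and let $V$ be the quotient of $\wh A_j$ by the terms of degree greater than $m$. The group $Q$ acts on $V$ through its retraction to $Q_j$. The degree $m$ part of $A_j$ is a trivial submodule of $V$, so $\sigma$ defines a class $[\sigma]\in H_1(\wt X;V)$. By~\eqref{eq:trivial}, the class $D[\sigma]$ is represented by $y\mapsto\iota_y\sigma$.

We claim that $[\sigma]$ is a finite sum of classes $(r-1)\otimes v$ with $r\in N_j$. Multiplication identifies
\[I_{F_j}\otimes_{\Z_p[[F_j]]}V=\wh T_{j,\ge1}\big/\big(\wh T_{j,\ge1}\,\fa_j+\wh T_{j,\ge m+2}\big).\]
The condition that $\sigma$ is a relation says that $[\sigma]$ lies in the image of $\fa_j$. Since $N_j$ is normal in $F_j$, this image is spanned by the elements $(r-1)a$ with $r\in N_j$ and $a\in\wh T_j$. The claim follows.

Therefore $y\mapsto\iota_y\sigma$ is a coboundary on $F_-$ and on each $F_k$ with $k\ge1$. The groups $F_-$ and $F_k$, for $k\ne j$, act trivially on $V$, which gives~(a). On $F_j$ we obtain $\iota_y\sigma=(y-1)v$ for some $v\in V$. The left hand side has degree $m$. Since $A_j$ is a domain and $\ol L_j\ne0$, the element $v$ has no terms of degree less than $m-1$. Let $u$ be its part of degree $m-1$.
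\end{proof}

For $x\in L_j^0$, the element $x\otimes1$ is a relation of degree zero. Hence $L_j^0$ is orthogonal to $L_+$. It follows that $\omega$ descends to $\ol L_1\oplus\dots\oplus\ol L_s$, which is the quotient of $L_+$ by $L_-\oplus\bigoplus_jL_j^0$.

For a vector space $S$ with a nonsingular skew-symmetric form, let $\omega_S\in S\otimes S$ be the tensor determined by $\iota_y\omega_S=y$ for all $y\in S$.

\begin{lemma}\label{lem:dichotomy}
For each $j\ge1$, one of the following holds.
\begin{enumerate}
\item[(I)] The ideal $\fb_j$ is contained in the ideal generated by $L_j\cap L_+^\perp$.
\item[(II)] The form $\omega$ is nonsingular on $\ol L_j$, the space $\ol L_j$ is orthogonal to $\ol L_k$ for all $k\ge1$ with $k\ne j$, and $\fb_j$ is generated by $L_j^0$ and a lift of $\omega_{\ol L_j}$.
\end{enumerate}
\end{lemma}

\begin{proof}
A homogeneous element $r\in\fb_j$ lies in $L_j\otimes T(L_j)$, and its image in $L_j\otimes A_j$ is a relation $\sigma$. The kernel of the map to $L_j\otimes A_j$ is $L_j\otimes\fb_j$.

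Suppose first that $u=0$ in Lemma~\ref{lem:contract}(b) for every relation. Then $\iota_y\sigma=0$ for all $y\in L_+$, so
\[r\in(L_j\cap L_+^\perp)\otimes T(L_j)+L_j\otimes\fb_j.\]
Induction on the degree of $r$ gives~(I).

Otherwise some relation has $u\ne0$. If $y\in L_j$ is orthogonal to $L_j$, then $\ol y\,u=0$, and so $\ol y=0$. Thus $\omega$ is nonsingular on $\ol L_j$. An element of $\ol L_j\otimes A_j$ is then determined by its contractions. So the image of any relation in $\ol L_j\otimes A_j$ is $\omega_{\ol L_j}u$, for its own $u$. Applying this to a relation with $u\neq0$, we find that $\omega_{\ol L_j}u=0$ in the domain $A_j$. Hence $\omega_{\ol L_j}=0$ in $A_j$. The same induction as before now gives the generators of $\fb_j$. Finally, a lift of $\omega_{\ol L_j}$ to $L_j\otimes\ol L_j$ is a relation. Lemma~\ref{lem:contract}(a) applied to it gives the orthogonality.
\end{proof}

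\subsection{The surface factors}

Case (II) resembles a closed surface in the boundary of a compression body. To deal with it we use the second homology of $W$.

First we record how $t$ acts. For $j\ge1$ the group $t(Q_j)$ is rigid, so by Theorem~\ref{thm:kurosh} it is conjugate into some $Q_k$. Here $k\ge1$, since subgroups of $Q_0$ are free. The same is true of $t^{-1}$. So $t$ permutes the nonzero independent subspaces $\ol L_1,\dots,\ol L_s$ of $Q^{\mathrm{ab}}\otimes\Q_p$. The preimage of their sum in $H$ is $L_+$, so $tL_+=L_+$. Note also that the map $H\to B$ factors through $Q^{\mathrm{ab}}\otimes\Q_p$.

\begin{lemma}\label{lem:surface}
In case \emph{(II)}, the kernel of $\ol L_j\to B$ is a Lagrangian of $\ol L_j$.
\end{lemma}

\begin{proof}
Let $S_a:=t^a\ol L_j$, for $a\in\Z/m$, be the distinct translates of $\ol L_j$. They are nonsingular and mutually orthogonal. Put $S:=\bigoplus_aS_a$ and $\Pi:=\ker(S\to B)$. The subspace $\Pi$ is isotropic, because $P$ is.

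The sequence $0\to I^2\to I\to B\to0$ of $G'$-modules gives a natural exact sequence
\[H_2(G';\Q_p)\to B\otimes B\to I^2/I^3.\]
The tensor $\omega_{S_0}$ vanishes in $A_j$, and hence in $I^2/I^3$. So the same is true of each $\omega_{S_a}$. Their images in $B\otimes B$ therefore lie in the image $\mathcal H$ of $H_2(\wt W;\Q_p)$.

Let $q$ be $1$ or a prime power dividing $m$. For a residue class $c$ modulo $q$, let $S^c$ be the sum of the $S_a$ with $a\equiv c$. The tensor $\omega_{S^c}=\sum_{a\equiv c}\omega_{S_a}$ is fixed by $t^q$. By Lemma~\ref{lem:finite}, $t^q-1$ is invertible on $\mathcal H$, so $\omega_{S^c}$ maps to zero in $B\otimes B$. This says that $\Pi\cap S^c$ contains its orthogonal complement in $S^c$, and so has at least half the dimension of $S^c$. Since $\Pi$ is isotropic, it follows that $\Pi$ is a Lagrangian of $S$ and that $\Pi=\bigoplus_c(\Pi\cap S^c)$.

Thus $\Pi$ is preserved by the projections onto the spaces $S^c$, for every such $q$. By the Chinese remainder theorem, the projection onto any $S_a$ is a product of these projections. So $\Pi=\bigoplus_a(\Pi\cap S_a)$, and each summand is a Lagrangian of $S_a$.
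\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Define
\[U:=(L_+\cap L_+^\perp)+(L_+\cap P).\]
The subspaces $L_+$ and $P$ are $t$-invariant, and $P$ is isotropic. So $U$ is an isotropic submodule. It contains $L_-$ and each $L_j^0$. In case (I) of Lemma~\ref{lem:dichotomy} we have $\fb_j\subset(U)$. In case (II), Lemma~\ref{lem:surface} shows that $\omega_{\ol L_j}$ lies in the ideal generated by the image of $L_j\cap P$, so again $\fb_j\subset(U)$. By~\eqref{eq:generators}, $\fb\subset(U)$.

If $\eta\in\pi'$ maps into $\gamma_\infty G'$, then its image in $F$ lies in $N$. Hence $\eta-1\in\fa$, and $\lt(\eta)\in\fb\subset(U)$.
\end{proof}

\section{Von Neumann $\rho$-invariants and infection}\label{sec:rho}

In this section we prove Theorems~\ref{thm:hom}, \ref{thm:satellite} and~\ref{thm:rank}.

\subsection{Properties of the invariant}

For a closed $3$-manifold $M$ and $\phi\colon\pi_1(M)\to\Gamma$, the invariant $\rho^{(2)}(M,\phi)\in\R$ has the following properties. For the first three see~\cite[Section~5]{COT1} and~\cite[Section~2]{COT2}, and for the last see~\cite{Cha}.
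\begin{enumerate}
\item[($\rho1$)] It depends only on $\ker\phi$, and changes sign with the orientation of $M$.
\item[($\rho2$)] If $Z$ is a $4$-manifold with $\psi\colon\pi_1(Z)\to\Gamma$, then the sum of the invariants of its boundary components is $\sigma^{(2)}(Z,\psi)-\sigma(Z)$, the difference between the $L^{(2)}$-signature and the ordinary signature.
\item[($\rho3$)] If $\phi\colon\pi_1(M_J)\to\Gamma$ has infinite cyclic image, then $\rho^{(2)}(M_J,\phi)=\rho_0(J)$. The numbers $\rho_0(J)$ span an infinite dimensional $\Q$-subspace of $\R$.
\item[($\rho4$)] For a nontrivial knot $K$ and any $\phi$, we have $|\rho^{(2)}(M_K,\phi)|\le10^8c(K)$.
\end{enumerate}

\begin{lemma}\label{lem:vanish}
Let $W$ be the exterior of a slice disc for $K$, with group $G$. Then $\rho^{(2)}(M_K,\phi)=0$ for the map $\phi\colon\pi_1(M_K)\to\Gamma:=G/\gamma_\infty G'$.
\end{lemma}

\begin{proof}
For $m\ge1$ the group $\Gamma_m:=G/\gamma_mG'$ is poly-torsion-free-abelian, and a meridian has infinite order in it. Since $W$ is a homology circle, \cite[Proposition~2.10]{COT1} shows that its homology over the skew field of fractions of $\Q[\Gamma_m]$ vanishes. So $b_2^{(2)}(W;\Gamma_m)=0$. The $\Gamma_m$ are amenable quotients of $\Gamma$ by nested normal subgroups with trivial intersection. In this situation $L^{(2)}$-Betti numbers converge~\cite[Theorem~13.3]{Lueck}, so $b_2^{(2)}(W;\Gamma)=0$. Both signatures in ($\rho2$) therefore vanish.
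\end{proof}

The next lemma is a variant of~\cite[Lemma~2.3]{CHL}.

\begin{lemma}\label{lem:glue}
Let $C$ be a solid torus or the figure eight knot exterior $Y$. Let $M_1$ and $M_2$ be closed $3$-manifolds containing $C$ and $-C$ respectively, with $H_1(C;\Q)\to H_1(M_2;\Q)$ injective. Let $M$ be obtained by deleting the interiors of these copies and gluing along the boundary. Suppose that $\phi_i\colon\pi_1(M_i)\to\Gamma$ agree on $\pi_1(C)$ and are injective on it. Then for the induced map $\phi$ on $\pi_1(M)$ we have
\[\rho^{(2)}(M,\phi)=\rho^{(2)}(M_1,\phi_1)+\rho^{(2)}(M_2,\phi_2).\]
\end{lemma}

\begin{proof}
Glue $M_1\times[0,1]$ to $M_2\times[0,1]$ along $C\times\{1\}$. The result is a $4$-manifold $Z$ over $\Gamma$, with boundary $M\sqcup-M_1\sqcup-M_2$. Consider the exact sequence
\[H_2(M_1)\oplus H_2(M_2)\to H_2(Z)\to H_1(C)\to H_1(M_1)\oplus H_1(M_2).\]
Over $\Q$ the first map is onto. Over the von Neumann algebra of $\Gamma$ its cokernel has dimension zero, because $C$ fibres over the circle and so has vanishing $L^{(2)}$-Betti numbers~\cite[Theorem~1.39]{Lueck}. Classes from the boundary lie in the radical of the intersection form, so both signatures of $Z$ vanish.
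\end{proof}

\subsection{Additivity}

The longitude of a knot is the boundary of a Seifert surface, whose lift represents $[\wt X]$. So its class in $H\otimes H$ is $\pm\omega_H$, which is nonzero if $\Delta_K\ne1$. This shows that the peripheral subgroup injects into $\Gamma_K$, as was needed to define $\rho_\infty$.

\begin{proof}[Proof of Theorem~\ref{thm:hom}]
Let $K_1,\dots,K_n$ be locally anisotropic, and suppose that $K:=K_1\#\cdots\#K_n$ is slice. We will show that $\sum_i\rho_\infty(K_i)=0$. This suffices. Indeed $-K_i$ is locally anisotropic and $K_i\#-K_i$ is slice, so it follows that $\rho_\infty$ respects all relations among locally anisotropic knots. It then defines a homomorphism on the subgroup of $\CC$ that they generate, and this extends to $\CC$ because $\R$ is divisible.

Let $W$, $\Gamma$ and $\phi$ be as in Lemma~\ref{lem:vanish}. We have
\[M_K=(\Sigma\times S^1)\cup X_{K_1}\cup\dots\cup X_{K_n},\]
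where $\Sigma$ is a sphere with $n$ holes, its boundary curves are the longitudes, and $S^1$ is the meridian. By Corollary~\ref{cor:injective}, each $\Gamma_{K_i}$ embeds in $\Gamma$. Form $\Gamma^+$ by amalgamating $\Gamma$ with $n$ copies of $\pi_1(Y)$, one along each of the $n$ peripheral subgroups.

Let $M_0$ be obtained from $M_K$ by replacing every $X_{K_i}$ by $Y$, and let $M_i:=X_{K_i}\cup-Y$ for $i\ge1$. All these manifolds have natural maps of their fundamental groups to $\Gamma^+$. Lemma~\ref{lem:vanish} and $n$ applications of Lemma~\ref{lem:glue} give
\[0=\rho^{(2)}(M_0)+\rho^{(2)}(M_1)+\dots+\rho^{(2)}(M_n).\]
By the normal form theorem for amalgams, $\Gamma_{K_i}*_{\Z^2}\pi_1(Y)$ embeds in $\Gamma^+$. Hence $\rho^{(2)}(M_i)=\rho_\infty(K_i)$ for $i\ge1$.

It remains to see that $\rho^{(2)}(M_0)=0$. The normal form theorem also shows that the kernel of $\pi_1(M_0)\to\Gamma^+$ is normally generated by the kernel of $\pi_1(\Sigma\times S^1)\to\Gamma$. The latter lies in $\pi_1(\Sigma)$, since $\pi_1(\Sigma)$ maps to zero in $H_1(W;\Z)$ and $S^1$ maps to a generator. The figure eight knot is fully amphichiral, so $Y$ has an orientation-reversing diffeomorphism that inverts the meridian and preserves the longitude. Thus the reflection in the $S^1$ factor of $\Sigma\times S^1$ extends to an orientation-reversing diffeomorphism of $M_0$. It preserves the kernel, so $\rho^{(2)}(M_0)=0$ by~($\rho1$).
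\end{proof}

\subsection{Infection}

Let $K=R_\eta(J)$. Collapsing $X_J$ to a solid torus gives a degree one map $X_K\to X_R$. The induced surjection $\pi_K\to\pi_R$ has kernel normally generated by $\pi_J'$. Now $\pi_J\subset\pi_K'$ and $\pi_J'=[\pi_J,\pi_J']$, so $\pi_J'$ lies in every term of the lower central series of $\pi_K'$. Therefore the map identifies $\Gamma_K$ with $\Gamma_R$. It also identifies the Alexander modules, the Milnor pairings and the leading terms, and it takes the meridian of $J$ to $\eta$.

Suppose that $M$ is a closed $3$-manifold containing $X_R$, and that $M(J)$ is obtained by replacing $X_R$ by $X_K$. Let $\phi\colon\pi_1(M)\to\Gamma$ send $\eta$ to an element of infinite order, and write $\phi$ also for its pullback to $M(J)$. Apply Lemma~\ref{lem:glue} with $C$ a neighbourhood of $\eta$ and $M_2=M_J$. By ($\rho3$) we obtain
\begin{equation}\label{eq:infect}
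\rho^{(2)}(M(J),\phi)=\rho^{(2)}(M,\phi)+\rho_0(J).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:satellite}]
Suppose that the connected sum $nK$ of $n\ge1$ copies of $K=R_\eta(J)$ is slice. Let $W$, $\Gamma$ and $\phi$ be as in Lemma~\ref{lem:vanish}. The map $\phi$ kills each copy of $\pi_J'$, so it factors through $\pi_1(M_{nR})$. The manifold $W$ is a filling of each of the $n$ summands. By Theorem~\ref{thm:main}, each copy of $\eta$ is nontrivial in $\Gamma$. It has infinite order, since $\Gamma$ is torsion-free. Applying~\eqref{eq:infect} $n$ times, we get
\[0=\rho^{(2)}(M_{nK},\phi)=\rho^{(2)}(M_{nR},\phi)+n\rho_0(J).\]
As $c(nR)\le n\,c(R)$, property ($\rho4$) gives $|\rho_0(J)|\le10^8c(R)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rank}]
Each knot $R_\eta(J)$ is locally anisotropic. If $\eta\notin\gamma_\infty\pi_R'$, then $\eta$ has infinite order in $\Gamma_R$. The formula in (i) is then~\eqref{eq:infect} for $M=X_R\cup-Y$. The rest of (i) follows from Theorem~\ref{thm:hom} and ($\rho3$).

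In (ii) we have $\gamma_\infty\pi_R'=1$, so (i) applies to every essential $\eta$. If $\eta$ is null-homotopic in $X_R$, then it is null-homotopic in the exterior of the standard slice disc for $R\#-R$. Cochran, Friedl and Teichner~\cite[Theorem~1.5]{CFT} proved that infecting a slice knot by any knot, along an infection curve that is null-homotopic in a slice disc exterior, gives a topologically slice knot. So $R_\eta(J)\#-R$ is slice for every $J$.
\end{proof}

\section{Examples}\label{sec:examples}

We finish with two families of non-slice knots. Neither needs a computer. Note that every element of $\pi_R'$ is represented by an infection curve, since a curve can be unknotted in $S^3$ by crossing changes with itself.

\begin{example}\textit{The knot $8_8$.}
The first example of~\cite{MP} is a single curve in the exterior of the ribbon knot $R=8_8$. This knot is not fibred, and
\[\Delta_R=(2t^2-2t+1)(t^2-2t+2).\]
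The prime $3$ is good, and both factors are irreducible over $\Q_3$. So the isotropic submodules of $H\otimes\Q_3$ are zero and the two primary components.

Choose $a\in\pi_R'$ whose class generates the module $H$, and let $b$ be its conjugate by a meridian. The classes $a$ and $b=ta$ are linearly independent modulo each isotropic submodule $U$. Let $w$ be any nontrivial word in the free group on two letters. Its leading term is a nonzero noncommutative polynomial, and substituting $a$ and $b$ gives a nonzero element of the tensor algebra of $(H\otimes\Q_3)/U$. So Theorem~\ref{thm:satellite} applies to every infection curve $\eta$ representing $w(a,b)$.

If $w$ lies in the $(n-1)$st derived subgroup of the free group, then $\eta\in\pi_R^{(n)}$. When $J$ has Arf invariant zero, $R_\eta(J)$ is then $n$-solvable~\cite[Proposition~3.1]{COT2}. It has infinite order as soon as $|\rho_0(J)|>8\cdot10^8$, a bound that is independent of $w$.
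\end{example}

\begin{example}\textit{The knot $5_2$ and the square knot.}
The non-fibred two-bridge knot $R=5_2$ has Alexander polynomial $2t^2-3t+2$, which is irreducible modulo $3$. By Corollary~\ref{cor:injective}, its group injects into the group of every concordance from $R$. Let $\eta\subset X_R$ be any essential infection curve, and let $J$ be a trefoil, so that $|\rho_0(J)|=4/3$. Infecting the ribbon knot $R\#-R$ along $\eta$ gives $R_\eta(J)\#-R$. The homomorphism of Theorem~\ref{thm:hom} takes the value $\pm4/3$ on this knot, so it has infinite order.

The same argument applies when $R$ is the trefoil, with $p=2$. In this case $R\#-R$ is the square knot. The last example of~\cite{MP} treats one curve in one of its summands, with companions such as a connected sum of $10^{10}$ trefoils. We see that every essential infection curve in the exterior of one summand works, and that a single trefoil suffices as the companion.
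\end{example}

\end{document}
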